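\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Perf}{\op{Perf}}\newcommand{\Coh}{\op{Coh}}\newcommand{\lc}{\op{lc}}
\newcommand{\THH}{\op{THH}}\newcommand{\TC}{\op{TC}}\newcommand{\HH}{\op{HH}}
\newcommand{\map}{\op{map}}\newcommand{\fib}{\op{fib}}\newcommand{\cofib}{\op{cofib}}
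\newcommand{\KS}{\op{K}^{\op{Sel}}}\newcommand{\dKS}{\op{dK}^{\op{Sel}}}
\newcommand{\Ei}{E^{\mathrm{inf}}}
\newcommand{\Disc}{\op{Disc}}\newcommand{\CG}{\op{CG}}\newcommand{\Calk}{\op{Calk}}

\begin{document}

\title{The fiber of the K-theoretic Artin map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the fiber of Clausen's Artin map for every projective scheme over $\Z$, however singular, and for every coherent sheaf of associative algebras on such a scheme. The fiber comes entirely from the archimedean place, so the map is an equivalence in positive characteristic. This fails for the affine plane, but it holds for all quasi-projective schemes once compact supports are imposed. The main new ingredient is a duality between the topological cyclic homology of perfect complexes and that of coherent complexes.
\end{abstract}

\section*{Introduction}

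Class field theory makes two assertions about the Artin map
$$\mathbb{A}_F^\times/F^\times\rightarrow \op{G}_F^{ab}$$
of a global field $F$. The first is that it exists. The second is that it is nearly an isomorphism: its image is dense, and its kernel is the identity component of the source, which comes from the archimedean places.

Clausen \cite{Cl} gave a vast generalization of the first assertion. Fix a prime $p$. To a small idempotent-complete $\Z$-linear stable $\infty$-category $\cP$ he attached the category $\lc_\cP=\op{Fun}_\Z(\cP,\op{D}^b(\op{LCA}_\aleph))$ of locally compact modules, and a map of spectra
$$\op{Art}_\cP:\KS(\lc_\cP)\rightarrow \dKS(\cP).$$
Here $\KS=L_1\op{K}\times_{L_1\TC}\TC$ is Selmer K-theory and $\dKS$ is a dual theory, Selmer K-homology. For $\cP=\Perf(F)$ this gives the $p$-part of the classical map on $\pi_1$. He left open the counterpart of the second assertion: for arithmetic schemes, what is $\op{K}(\lc_\cP)$, and how far is $\op{Art}_\cP$ from an equivalence (\cite{Cl} Remark 0.10)? We answer these questions here.

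Throughout, $\TC$ and $\KS$ are $p$-completed, and $\map$ denotes a mapping spectrum. We let $X$ be a projective $\Z$-scheme and $\cA$ a coherent sheaf of associative $\cO_X$-algebras. No regularity, reducedness or flatness is assumed. Examples are $\cA=\cO_X$ and any ring which is finitely generated as an abelian group, such as the group ring of a finite group. Write $\Perf(\cA)$ for perfect complexes of right modules, $\Coh(\cA)$ for bounded coherent complexes of left modules, and $\op{G}(\cA)=\op{K}(\Coh(\cA))$.

Our main theorem is the following.

\begin{theorem}\label{main}
Let $\cP=\Perf(\cA)$.
\begin{enumerate}
\item There is a cofiber sequence $\op{G}(\cA)\rightarrow\op{G}(\cA_\R)\rightarrow\op{K}(\lc_\cP)$, and likewise for every localizing invariant.
\item If $p$ is odd, there is a fiber sequence
$$L_{K(1)}\op{G}(\cA_\R)\rightarrow\KS(\lc_\cP)\overset{\op{Art}_\cP}{\longrightarrow}\dKS(\cP).$$
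If $p=2$, the fiber of $\op{Art}_\cP$ is the $K(1)$-local homotopy orbit spectrum of a $C_2$-action on $L_{K(1)}\op{G}(\cA_\C)$.
\end{enumerate}
In particular $\op{Art}_\cP$ is an equivalence, at every prime, whenever $\cA\otimes\Q=0$.
\end{theorem}

\begin{remark}
For the ring of integers of a number field and $p$ odd, $\pi_2$ of the fiber is $\Z_p(1)^{r_2}$. This is the Tate module of the identity component of the idele class group. A related archimedean discrepancy is the subject of \cite{Cl2}.
\end{remark}

Projectivity cannot simply be dropped: $\op{Art}$ is not an equivalence for the affine plane over $\F_\ell$ with $\ell\neq p$ (Proposition \ref{plane}). The remedy is to impose compact supports. Let $U\subset X$ be open, let $\mathcal{I}$ be the ideal of its complement, and put $\cA_m=\cA/\mathcal{I}^m\cA$.

\begin{definition}
Put $\op{C}(\cA)=\cofib(\KS(\Perf(\cA))\rightarrow\KS(\Perf(\cA_\R)))$. The \emph{idele class spectrum} of $U$ is
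$$\op{C}(U,\cA)=\fib\big(\op{C}(\cA)\rightarrow\varprojlim_m\op{C}(\cA_m)\big).$$
\end{definition}

\begin{theorem}\label{open}
There is an Artin map $\op{C}(U,\cA)\rightarrow\dKS(\Coh(\cA|_U))$. For $p$ odd, its fiber is the fiber of $L_{K(1)}\op{K}(\cA_\R)\rightarrow L_{K(1)}\op{K}((\cA_1)_\R)$. For $p=2$ one replaces $\R$ by $\C$ and takes $K(1)$-local homotopy orbits for a $C_2$-action. In particular the map is an equivalence whenever $U\otimes\Q$ is empty.
\end{theorem}

If $U$ is regular and $\cA=\cO_X$, the target is $\dKS(U)$. The theorem is then an analog in all degrees of the wildly ramified class field theory of Kato--Saito \cite{KS}, and it needs no hypothesis on the compactification.

Both theorems rest on the following local duality at $p$.

\begin{theorem}\label{local}
The pairing $\Perf(\cA)\otimes_\Z\Coh(\cA)\rightarrow\Perf(\Z)$ makes each of $\TC(\Perf(\cA))$ and $\TC(\Coh(\cA))$ the $\TC(\Z)$-linear dual of the other.
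\end{theorem}

\begin{remark}
For a finite ring $A$ of $p$-power order, the $\TC(\Z)$-linear dual of $\TC(A)$ is a shift of its Anderson dual (\cite{Cl} Theorem 1.18). With McCarthy's theorem this gives
$$\op{Hom}(\op{K}_n(A),\Q_p/\Z_p)\simeq\TC_{-n-2}(\Coh(A))\qquad(n\geq1).$$
So the nilpotent part of K-theory, which devissage removes from G-theory, reappears in dual form in the negative $\TC$-groups of the derived category.
\end{remark}

\begin{remark}
For number rings, the $K(1)$-local duality is due to Blumberg--Mandell \cite{BM}, and to Cho \cite{Cho} at $p=2$. Braunling \cite{Br} expressed it through locally compact modules modulo real vector spaces, building on \cite{AB}, and suspected that Clausen's source spectrum is slightly too large. Our Section \ref{k1} derives the $K(1)$-local statement we need from classical etale duality, and we claim little novelty for it.

At $p$, the closest results are the dualities of Sato \cite{Sa}, Bhatt--Lurie \cite{Bh}, Tang \cite{Ta} and Jannsen--Saito--Zhao \cite{JSZ}, which concern smooth or semistable geometry. For $\THH$ alone there is Campbell's Koszul duality \cite{Ca}. What is new here is the duality at $p$ for singular, noncommutative and open $\cA$, the calculation of $\op{K}(\lc_\cP)$ in all dimensions, and the determination of the fiber of $\op{Art}$.
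\end{remark}

\begin{remark}
We do not identify the $C_2$-action at $p=2$. We also say nothing about the map $\op{K}\rightarrow\KS$ in low degrees, which involves problems such as the Tate conjecture.
\end{remark}

\tableofcontents

\section{Duality for topological cyclic homology}

In this section we prove Theorem \ref{local}, in an axiomatic form.

\subsection{Admissible categories}

\begin{definition}
Let $\cC$ be a small $\Z$-linear stable $\infty$-category. Put $\cD=\op{Fun}_\Z(\cC,\Perf(\Z))$ and $\cD_0=\op{Fun}_\Z(\cC,\Perf(\F_p))$. We call $\cC$ \emph{admissible} if:
\begin{enumerate}
\item the mapping complexes of $\cC$ are perfect over $\Z$;
\item $\THH(\cC)$ is bounded below, and $\THH(\cC)/p$ has finite homotopy groups;
\item $\cD_0$ is smooth over $\F_p$, and its mapping spectra are bounded above.
\end{enumerate}
\end{definition}

\begin{theorem}\label{tcdual}
If $\cC$ is admissible, evaluation induces equivalences
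$$\TC(\cD)\simeq\map_{\TC(\Z)}(\TC(\cC),\TC(\Z)),\qquad\TC(\cC)\simeq\map_{\TC(\Z)}(\TC(\cD),\TC(\Z)).$$
\end{theorem}

Theorem \ref{local} follows from this and the next proposition. Its smoothness assertion is a variant of results of Lunts and of Elagin--Lunts--Schn\"urer \cite{ELS}.

\begin{proposition}\label{adm}
The category $\cC=\Perf(\cA)$ is admissible, and $\cD=\Coh(\cA)$.
\end{proposition}
\begin{proof}
Regard $\cA$ as an algebra on $\mathbb{P}^n_\Z$. A $\Z$-linear functor $\Perf(\cA)\rightarrow\mathcal{E}$ is the same as a left $\cA$-module in $\Perf(\mathbb{P}^n)\otimes\mathcal{E}$. Hence $\cD=\Coh(\cA)$ and $\cD_0=\Coh(\cA_0)$, where $\cA_0=\cA\otimes^L\F_p$. Condition 1 and the boundedness in condition 3 are clear. By Zariski descent $\THH(\cC)$ is $(-n)$-connective. Its base change along $\THH(\Z)\rightarrow\F_p$ is the cohomology of the sheaf $\HH(\cA_0/\F_p)$, which is connective with coherent homotopy. This gives condition 2.

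For $x\in\cD_0$ let $x^*$ be the Serre dual right module. Then $\map(x,y)=\map(\Delta_*\cA_0,y\boxtimes x^*)$ in $\Coh(\cA_0\boxtimes\cA_0^{op})$. So for smoothness it suffices to show that
$$\Coh(\cB)\otimes_{\F_p}\Coh(\cB')\rightarrow\Coh(\cB\boxtimes\cB')$$
is an equivalence for connective bounded coherent algebras $\cB,\cB'$ on projective spaces over $\F_p$. It is fully faithful by the K\"unneth formula.

We prove that exterior products generate by noetherian induction on the two supports. By devissage we may assume that $\cB$ and $\cB'$ are discrete without nilpotent ideals. Since $\F_p$ is perfect, each is Azumaya over a smooth center on a dense open of its support. On the product of these opens every coherent complex is perfect. So $\Coh(\cB\boxtimes\cB')$ is generated by the $\cB(i)\boxtimes\cB'(j)$ together with modules supported on the complement, and the induction hypothesis applies to the latter.
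\end{proof}

For the rest of the section $\cC$ is admissible. We put $\cC_0=\cC\otimes\F_p$ and write
$$O,\ M,\ N\quad\text{and}\quad O_0,\ M_0,\ N_0$$
for $\THH$ of $\Z,\cC,\cD$ and of $\F_p,\cC_0,\cD_0$.

\subsection{Working modulo a complex of type 2}

Let $\T$ be the circle group. For a cyclotomic spectrum $Y$, we define $\TC(Y)$ as the $p$-completed equalizer of $\op{can},\varphi:Y^{h\T}\rightarrow(Y^{tC_p})^{h\T}$. Recall from \cite{Cl} Section 1.3 the cofiber sequence
$$\TC(\Z)\rightarrow R\rightarrow\omega_{TC},\qquad R=L_{K(1)}\TC(\Z).$$
By \cite{Cl} Theorem 1.18, $\omega_{TC}$ is the $\Z_p$-Anderson dual of $\TC(\Z)$. In particular it is bounded above.

Following the method of Hahn--Wilson \cite{HW}, we fix a finite $p$-local spectrum $V$ of type $2$. Call a spectrum \emph{$V$-complete} if it receives only null maps from $V$-acyclic spectra. Every $p$-complete $\Z$-module is $V$-complete, and the property passes to limits. So all the spectra in Theorem \ref{tcdual} are $V$-complete, and it is enough to prove the theorem after tensoring with $V$.

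\begin{lemma}\label{nil}
Let $Y$ be an $O$-module in spectra with $\T$-action, and let $Y'=Y\otimes V$. Then $Y'^{t\T}\simeq(Y'^{tC_p})^{h\T}$, and the Tate constructions of $Y'^{tC_p}$ for $\T$ and for $C_p$ vanish.
\end{lemma}
\begin{proof}
Let $\Lambda=\tau_{\geq0}\TC(\Z)$. Then $Y_{\widehat p}$ is equivariantly a module over $\Lambda$ with trivial action. Since $R\otimes V=0$ and $\omega_{TC}$ is bounded above, $\Lambda\otimes V$ is bounded. So it is a finite extension of $\Lambda$-modules restricted from $\F_p$. Therefore $Y'=Y_{\widehat p}\otimes_\Lambda(\Lambda\otimes V)$ is a finite extension of objects of $\op{D}(\F_p)^{B\T}$.

For such an object $Y''$ we have $Y''^{tC_p}=Y''^{t\T}\otimes_{\F_p^{t\T}}\F_p^{tC_p}$ (cf.\ \cite{NS} Lemma IV.4.12). Moreover $\F_p^{tC_p}$ is coinduced from $\F_p^{t\T}$ as a module with residual circle action. The claims follow.
\end{proof}

\begin{remark}
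Usually $N$ is not bounded below. But the proof of the lemma supplies the Tate orbit lemma which is needed in \cite{NS} Theorem II.4.10. So for $\Z$-linear categories our $\TC$ agrees with the classical one modulo $V$, and this is all that $\KS$ and $\dKS$ see of it.
\end{remark}

For a cyclotomic spectrum $Y$ put
$$F(Y)=\fib(\varphi:Y\rightarrow Y^{tC_p}).$$
We give $F(Y)$ the zero Frobenius, so that $F(Y)\rightarrow Y$ is a cyclotomic map. The norm then gives a natural map
$$\rho:\Sigma F(Y)_{h\T}\rightarrow\TC(F(Y))\rightarrow\TC(Y).$$
If $Y$ is a cyclotomic $O$-module tensored with $V$, Lemma \ref{nil} gives $F(Y)^{t\T}\simeq Y^{t\T}$ and a fiber sequence
\begin{equation}\label{seq}
\Sigma F(Y)_{h\T}\overset{\rho}{\longrightarrow}\TC(Y)\rightarrow Y^{t\T}.
\end{equation}

\subsection{The fiber of Frobenius}

Our goal in this subsection is the following form of Serre duality.

\begin{proposition}\label{serre}
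The map $F(N)\rightarrow\map_O(M,F(O))$ is an equivalence modulo $p$.
\end{proposition}

We will use $\THH$ with coefficients. Let $\mathcal{E}$ be a small stable $\infty$-category and $g$ a colimit-preserving endofunctor of $\op{Ind}(\mathcal{E})$. The Tate diagonal on the cyclic bar construction gives a Frobenius
$$\THH(\mathcal{E};g)\rightarrow\THH(\mathcal{E};g^p)^{tC_p}$$
(see \cite{KMN}, Theorems D and E, for the case of rings). Let $F(\mathcal{E};g)$ be its fiber. We need these standard properties.
\begin{enumerate}
\item[(i)] $F(\mathcal{E};g)$ is exact in $g$, and $F(\mathcal{E};\op{id})=F(\THH(\mathcal{E}))$.
\item[(ii)] The Frobenius is natural for exact functors $u$ equipped with a transformation $ug\rightarrow g'u$, and it is lax symmetric monoidal in the pair $(\mathcal{E},g)$.
\item[(iii)] Let $u:\mathcal{E}'\rightarrow\mathcal{E}$ be exact and let $v:\op{Ind}(\mathcal{E})\rightarrow\op{Ind}(\mathcal{E}')$ preserve colimits. Then $u$ induces an equivalence $F(\mathcal{E}';vu)\simeq F(\mathcal{E};uv)$.
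\end{enumerate}
In (iii), the triangle identity for $u$ and its right adjoint shows that the induced maps on the source and target of Frobenius are the cyclic invariance equivalences. Recall also that $\pi_*O_0=\F_p[\mu_0]$ with $|\mu_0|=2$, and that $\varphi$ identifies $O_0^{tC_p}$ with $O_0[\mu_0^{-1}]$ (\cite{NS} Section IV.4).

The next lemma is a version of the noncommutative Cartier isomorphism of Kaledin and Mathew (see \cite{Ma}).

\begin{lemma}\label{segal}
$F(N_0)$ is bounded above.
\end{lemma}
\begin{proof}
By smoothness, the identity of $\op{Ind}(\cD_0)$ lies in the thick subcategory generated by the functors $g=y\otimes_{\F_p}\map(x,-)$ with $x,y\in\cD_0$. By (iii) we have $F(\cD_0;g)=F(\F_p;\map(x,y))$. Write $\map(x,y)=\F_p\otimes W$, where $W$ is a sum of spheres of dimensions bounded above. Then $F(\F_p;\map(x,y))$ is the fiber of
$$O_0\otimes W\rightarrow(O_0\otimes W^{\otimes p})^{tC_p}.$$

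For finite $W$ this fiber is $F(O_0)\otimes W$, by (i). The ring $(O_0^{tC_p})^{tC_p}$ is a $V$-acyclic $\F_p$-algebra by Lemma \ref{nil}, so it vanishes. Hence the target above is $(F(O_0)\otimes W^{\otimes p})^{tC_p}$. Now $F(O_0)$ is bounded above, and the Tate construction commutes with filtered colimits that are uniformly bounded above. Passing to the colimit over finite subsums of $W$, we find that the fiber is always $F(O_0)\otimes W$. This is bounded above.
\end{proof}

\begin{lemma}\label{hh}
Evaluation induces an equivalence $\HH(\cD_0/\F_p)\simeq\HH(\cC_0/\F_p)^\vee$.
\end{lemma}
\begin{proof}
In this proof everything is $\F_p$-linear. Let $e:\op{Ind}(\cC_0)\otimes\op{Ind}(\cD_0)\rightarrow\op{D}(\F_p)$ be evaluation. For an endofunctor $g$ of $\op{Ind}(\cD_0)$, let $g^\dagger$ be the endofunctor of $\op{Ind}(\cC_0)$ representing $f\mapsto\op{Nat}(e\circ(f\otimes g),e)$. The universal transformation induces a map
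$$\HH(\cD_0;g)\rightarrow\HH(\cC_0;g^\dagger)^\vee,$$
natural and exact in $g$. For $c\in\cC_0$, condition 1 puts $\map(c,-)$ in $\cD_0$, where it corepresents $e(c,-)$. So $\op{id}^\dagger=\op{id}$ by Yoneda, and for $g=\op{id}$ we get the map in the statement.

By smoothness it suffices to treat $g=y\otimes\map(x,-)$. Let $y^*\in\op{Ind}(\cC_0)$ represent $c\mapsto y(c)^\vee$. Yoneda gives $g^\dagger=y^*\otimes e(-,x)$. By cyclic invariance our map becomes
$$\map(x,y)\rightarrow e(y^*,x)^\vee=\map(y^*,x^*)=\map(x,y).$$
It is natural in $x$, so it is determined by the image of $\op{id}_y$. That class comes from $\HH(\F_p)$ through the functor $\Perf(\F_p)\rightarrow\cD_0$ picking out $y$. Pairing with it is therefore induced by $e(-,y)$, and is the evaluation $e(y^*,y)\rightarrow\F_p$. So our map is the identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{serre}]
First we show that
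\begin{equation}\label{serre0}
F(N_0)\rightarrow\map_{O_0}(M_0,F(O_0))=\map_O(M,F(O_0))
\end{equation}
is an equivalence. Both sides are bounded above, by Lemma \ref{segal} and condition 2. So we may check this modulo $\mu_0$. As $\varphi(\mu_0)$ is a unit, $F(N_0)/\mu_0=N_0/\mu_0=\HH(\cD_0/\F_p)$ and $F(O_0)/\mu_0=\F_p$. The reduction of \eqref{serre0} is then the map of Lemma \ref{hh}.

Any $\Z$-linear exact endofunctor $h$ of $\Perf(\F_p)$ acts on $\cD_0$ by composition, compatibly with the evaluation $\cC\otimes_\Z\cD_0\rightarrow\Perf(\F_p)$. By (ii) we obtain a map
$$\beta(h):F(\cD_0;h)\rightarrow\map_O(M,F(\F_p;h)),$$
natural and exact in $h$. For $h=\op{id}$ it is \eqref{serre0}.

Let $i^*$ and $i_*$ be extension and restriction of scalars along $\Z\rightarrow\F_p$. The Postnikov filtration of $\F_p\otimes_\Z\F_p$ gives a cofiber sequence $\Sigma\op{id}\rightarrow i^*i_*\rightarrow\op{id}$ of $\Z$-linear functors. So $\beta(i^*i_*)$ is an equivalence. On the other hand $i_*i^*=\op{id}/p$. By (iii) and (i), the functor $i_*$ gives equivalences
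$$F(\cD_0;i^*i_*)\simeq F(N)/p,\qquad F(\F_p;i^*i_*)\simeq F(O)/p.$$
Since $i_*$ commutes with evaluation, they identify $\beta(i^*i_*)$ with the map in the statement.
\end{proof}

\begin{remark}
For $\THH(\Z)$ itself, the two-step filtration just used is the one behind the topological Sen operator of \cite{De}. The point is that it also applies to $\Coh(\cA)$, with third term $\Coh(\cA_0)$, although the latter is not the base change of the former.
\end{remark}

\subsection{The trace}

Let $I$ be the Brown--Comenetz dual of the sphere with $\pi_0I=\Q_p/\Z_p$, and put $J=\Sigma^{-2}I$. We write $J^Y=\map(Y,J)$. Let $\Gamma$ be the fiber of $L_1$-localization on $p$-local spectra. It is smashing, and $\Gamma V=V$. If $Y$ is a $\Z$-module or is bounded above, then $\Gamma Y=\Sigma^{-1}Y/p^\infty$.

The group $\pi_0\omega_{TC}$ is free on $\epsilon=f\cdot[p]$, where $f$ generates $\TC_{-1}(\Z)=\TC_{-1}(\F_p)$ (\cite{Cl} Section 1.3). Define
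$$\tau:\Gamma\TC(\Z)=\Sigma^{-2}\omega_{TC}/p^\infty\rightarrow J$$
by $\epsilon/p^k\mapsto1/p^k$. By \cite{Cl} Theorem 1.18, for any $\TC(\Z)$-module $Y$ the map $\tau$ induces
\begin{equation}\label{and}
\map_{\TC(\Z)}(Y,\TC(\Z))\otimes V\simeq J^Y\otimes V.
\end{equation}

\begin{lemma}\label{gor}
The composite $\Gamma\Sigma F(O)\overset{\rho}{\rightarrow}\Gamma\TC(\Z)\overset{\tau}{\rightarrow}J$ induces an equivalence of $O$-modules $\Gamma\Sigma F(O)\simeq J^O$.
\end{lemma}
\begin{proof}
By \cite{BoM} and \cite{Ro}, $\pi_*(O/p)=\F_p[\mu]\otimes\Lambda[\lambda]$ with $|\mu|=2p$ and $|\lambda|=2p-1$, and $\varphi$ is the localization at $\mu$. Hence $\pi_*(F(O)/p)$ is a shift of the linear dual of $\pi_*(O/p)$, with one-dimensional socle in degree $-2$. (This Gorenstein property is studied in \cite{Gr}.) It suffices to show that the composite is nonzero on the socle.

Every element of order $p$ in $\pi_{-2}\Gamma\Sigma F(O)=\pi_{-2}(F(O)/p^\infty)$ comes from the socle. So, using the cyclotomic map $i_*:O_0\rightarrow O$, it suffices to show that each of the maps
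$$\F_p=\pi_{-2}\Sigma F(O_0)\rightarrow\pi_{-2}\Sigma F(O_0)_{h\T}\overset{\rho}{\longrightarrow}\pi_{-2}\Gamma\TC(\F_p)\overset{\tau i_*}{\longrightarrow}\Q_p/\Z_p$$
is injective.

For the first, $F(O_0)$ has homotopy only in odd degrees, so its homotopy orbit spectral sequence collapses. For the second, apply $\Gamma$ to the $p$-complete fiber sequence $\Sigma F(O_0)_{h\T}\rightarrow\TC(\F_p)\rightarrow\op{TP}(\F_p)$ given by \eqref{seq}, and use that $\TC_0(\F_p)\simeq\op{TP}_0(\F_p)$.

For the third, $\pi_{-2}\Gamma\TC(\F_p)=(\Q_p/\Z_p)\cdot f$. Since $\TC(\F_p)$ is $K(1)$-acyclic, $i_*$ lifts uniquely to a $\TC(\Z)$-linear map $\TC(\F_p)\rightarrow\Sigma^{-1}\omega_{TC}$. Comparison with $\op{K}(\F_p)\rightarrow\op{K}(\Z_p)\rightarrow\op{K}(\Q_p)$ shows that this lift sends $1$ to $\pm[p]$. Hence it sends $f$ to $\pm\epsilon$.
\end{proof}

\subsection{The proof of Theorem \ref{tcdual}}

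Put $M'=M\otimes V^\vee$, $N'=N\otimes V$ and $Q=O\otimes V^\vee\otimes V$. There is a cyclotomic pairing $M'\otimes N'\rightarrow Q$, and a trace $\TC(Q)\rightarrow\Gamma\TC(\Z)\rightarrow J$. By \eqref{and} it suffices to show that $\TC(M')\rightarrow J^{\TC(N')}$ is an equivalence and that $\TC(M')$ has finite homotopy groups.

Put $G=\Sigma F(N')$. Composing with $\rho$, the trace gives a $\T$-equivariant map $\Sigma F(Q)\rightarrow J$, hence an equivariant pairing $M'\otimes G\rightarrow J$. By Proposition \ref{serre} and Lemma \ref{gor} it identifies $G$ with $J^{M'}$. As $M'$ has finite homotopy groups, it also identifies $M'$ with $J^G$.

To a cyclotomic spectrum $Y$ attach the diagram $\mathbf{Y}=(Y^{h\T}\rightrightarrows(Y^{tC_p})^{h\T})$. This construction is lax symmetric monoidal for the pointwise tensor product. For any diagram $\mathbf{Y}=(Y_0\rightrightarrows Y_1)$, the functor $\mathbf{Z}\mapsto J^{\op{eq}(\mathbf{Z}\otimes\mathbf{Y})}$ is represented by a diagram $\mathbf{Y}^\vee$. Evaluating on the constant diagram and the two corepresentable ones gives
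$$\op{eq}(\mathbf{Y}^\vee)=J^{\op{eq}\mathbf{Y}},\qquad Y_0^\vee=J^{\fib(Y_0\rightarrow Y_1\oplus Y_1)},\qquad Y_1^\vee=J^{\Sigma^{-1}Y_1}.$$
Our pairing gives a map $\mathbf{M}'\rightarrow\mathbf{N}'^\vee$. We check that it is an equivalence at both vertices.

For $\mathbf{Y}=\mathbf{N}'$, the map $F(N')\rightarrow N'$ identifies $Y_1$ with $\Sigma^{-1}G^{t\T}$, by Lemma \ref{nil}. It also identifies $\fib(Y_0\rightarrow Y_1\oplus Y_1)$ with the fiber of $\op{can}$ on $F(N')^{h\T}$, which is $G_{h\T}$. The pairing of $M'$ with $F(N')$ lands in $F(Q)$, whose $\TC$ is $\Sigma F(Q)_{h\T}$. So the two components are the middle and right vertical maps in the map of norm sequences induced by $M'\otimes G\rightarrow J$:
$$\xymatrix{\Sigma M'_{h\T}\ar[r]\ar[d]&M'^{h\T}\ar[r]\ar[d]&M'^{t\T}\ar[d]\\ J^{\Sigma^{-1}G^{h\T}}\ar[r]&J^{G_{h\T}}\ar[r]&J^{\Sigma^{-2}G^{t\T}}.}$$
The middle map is an equivalence because $M'=J^G$. The left one is an equivalence because $G^{h\T}=J^{M'_{h\T}}$ and $M'_{h\T}$ has finite homotopy groups. Hence so is the right one, and $\TC(M')\simeq J^{\TC(N')}$.

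It remains to prove finiteness. On uniformly bounded below cyclotomic spectra, $\TC/p$ commutes with products, and also with colimits by \cite{CMM} Theorem 2.7. Let $\prod S$ be any product of copies of the sphere. Since $M'$ is of finite type, $M'\otimes\prod S\simeq\prod M'$. Hence $\TC(M')\otimes\prod S\simeq\prod\TC(M')$. The lowest homotopy group of a bounded below spectrum with this property is finitely generated. Coning off generators and continuing, we see that all homotopy groups of $\TC(M')$ are finitely generated. They are torsion, so they are finite.\qed

\medskip
We record one more consequence for use with open schemes.

\begin{lemma}\label{cont}
Let $\cA_m$ be as in the introduction. Then $\varinjlim\TC(\Coh(\cA_m))\otimes V\simeq\TC(\varinjlim\Coh(\cA_m))\otimes V$.
\end{lemma}
\begin{proof}
Let $Y_m=\THH(\Coh(\cA_m))\otimes V$ and $Y=\varinjlim Y_m$. The spectra $\THH(\Perf(\cA_m))$ are uniformly bounded below, so the $F(Y_m)$ are uniformly bounded above by Proposition \ref{serre}. The spectrum $\varinjlim Y_m^{tC_p}$ is an $O^{tC_p}$-module tensored with $V$, so its Tate construction vanishes by Lemma \ref{nil}. Hence
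$$Y^{tC_p}=(\varinjlim F(Y_m))^{tC_p}=\varinjlim F(Y_m)^{tC_p}=\varinjlim Y_m^{tC_p},$$
and $F(Y)=\varinjlim F(Y_m)$. Both $F(-)_{h\T}$ and $F(-)^{t\T}$ therefore commute with this colimit. Now apply \eqref{seq}.
\end{proof}

\section{Duality after $K(1)$-localization}\label{k1}

In this section we treat the part of the Artin map which is governed by etale cohomology. Write
$$E=L_{K(1)}\op{K},\qquad\Ei=\fib(E\rightarrow L_{K(1)}\TC).$$
Let $d=\map(-,\omega)$ be Clausen's duality $d_{K(1)}$, where $\omega=\omega_{K(1)}$. We have $E(\cC)=E(\cC[1/p])$ for every $\Z$-linear $\cC$ (\cite{BCM} Theorem 1.1). By the Dundas--Goodwillie--McCarthy theorem, $\Ei$ is truncating: it inverts $B\rightarrow\pi_0B$ for connective $B$.

\subsection{Reduction to regular schemes}

A morphism of pairs $(X',\cA')\rightarrow(X,\cA)$ is a map $f:X'\rightarrow X$ together with an algebra map $f^*\cA\rightarrow\cA'$. We consider two kinds of functors of pairs. One is the covariant functor $E(\Coh(\cA))$. The others are the contravariant functors $H(\Perf(\cA))$, for $H$ a truncating $K(1)$-local localizing invariant.

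\begin{lemma}\label{dev}
Let $\Phi$ be one of these functors, or the fiber of a natural map from one of them to a shifted $d$-dual of another. If $\Phi$ vanishes on $(X,\cO_X)$ for all regular connected $X$, then $\Phi=0$. The same holds for pairs over $\Z[i]$.
\end{lemma}
\begin{proof}
For $U\subset X$ open with complement $Z$, let $\Phi(U,\cA)$ be the relative term of $\Phi$ on $(Z,\cA|_Z)\rightarrow(X,\cA)$. We claim the following.
\begin{enumerate}
\item[(a)] $\Phi$ is invariant under nilpotent thickenings of $X$ or of $\cA$.
\item[(b)] $\Phi(U,\cA)$ is invariant under morphisms of pairs which are isomorphisms over $U$.
\item[(c)] Let $X$ be integral and $f:X'\rightarrow X$ finite, flat and surjective, with an action of a finite group $G$. Suppose $f$ is generically a $G$-Galois cover followed by a radicial map. Then for small dense $U$, $\Phi(U,\cA)$ is the $G$-homotopy fixed points of $\Phi(f^{-1}U,f^*\cA)$.
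\end{enumerate}
Recall that $K(1)$-locally the homotopy orbits and fixed points of a finite group agree. So $d$ respects (c), and it suffices to check the claims for the two kinds of functors.

For $H(\Perf)$, claims (a) and (b) are the nilinvariance, excision and cdh descent of truncating invariants (\cite{LT} Corollaries 3.5 and 3.6, Theorem A.2). Here one factors a morphism through $(X',f^*\cA)$, and uses that a map of coherent algebras which is an isomorphism over $U$ gives a Milnor square, by Artin--Rees. For (c), $H$ satisfies finite flat descent \cite{CMNN}. By (a) and (b), the \v{C}ech nerve of $f$ may be replaced by $G^\bullet\times X'$.

For $E(\Coh)$, claims (a) and (b) are devissage and localization. Claim (c) is Galois descent \cite{CMNN} together with invariance under radicial maps. In characteristic $p$ all terms vanish. In other characteristics, a radicial map has degree prime to $p$ and pullback along it is an equivalence, so pushforward is one too.

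Now induct on $\dim X$. The induction hypothesis gives $\Phi(X,\cA)=\Phi(U,\cA)$ for all dense $U$. By (a) we may assume that $\cA$ has no nilpotent ideals. Replace $X$ by the spectrum of the center of $\cA$ and separate its components using (b). Then $X$ is integral and $\cA$ is generically central simple.

By de Jong (\cite{dJ} Theorem 5.13 and Corollary 5.15) there is a projective Galois alteration $X'\rightarrow X$ with $X'$ regular whose function field splits $\cA$. After blowing up outside $U$ it becomes finite flat. By (b) and (c), it suffices to show that $\Phi(U',\cA')=0$, where $U'$ and $\cA'$ are the pullbacks to $X'$. We may assume that $\cA'\simeq M_r(\cO)$ over $U'$. The sections of $\cA'\times M_r(\cO_{X'})$ which agree over $U'$ form a coherent algebra mapping to both factors, isomorphically over $U'$. So by (b) and Morita invariance, $\Phi(U',\cA')=\Phi(X',\cO_{X'})=0$.
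\end{proof}

\begin{proposition}\label{rigid}
For $\cC=\Perf(\cA)$ we have $\Ei(\cC)\simeq\fib(E(\cC)\rightarrow E(\cC\otimes\Z_p))$.
\end{proposition}
\begin{proof}
We must show that $\Ei(\cC\otimes\Z_p)=0$. By Lemma \ref{dev} we may assume $\cA=\cO_X$. On $X_{\Z_p}$, the functor $\Ei/p$ is an etale Postnikov sheaf (\cite{CM} Theorem 1.3). Its stalks are its values on strict henselizations, and by rigidity these only depend on the residue field (\cite{CMM} Theorems 2.7 and A). So the stalks vanish along the special fiber, where they are modules over $E(\F_p)=0$. By proper base change its homotopy sheaves have no cohomology.
\end{proof}

\subsection{The real place and the global pairing}

Let $\oo=\Z$ if $p$ is odd and $\oo=\Z[i]$ if $p=2$. In this subsection $X$ lies over $\oo$.

Choose an $\oo$-algebra map $\oo\otimes\Z_p\rightarrow\C$. For $\oo$-linear $\cC$ it gives a factorization of $E(\cC)\rightarrow E(\cC_\R)$ through $E(\cC\otimes\Z_p)$. For $p=2$ this is because $\oo\otimes\R=\C$. For $p$ odd, we follow the map to $E(\cC_\C)$ by one half of the transfer. With Proposition \ref{rigid} we obtain a nullhomotopy
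$$\eta\quad\text{of}\quad\Ei(\Perf(\cA))\rightarrow E(\Perf(\cA_\R)).$$
It is natural in $\cA$. It is also compatible with the pairing against $E(\Coh(\cA))$ and with the corresponding nullhomotopy for $\oo$ itself.

Clausen's fundamental class $\op{j}\in\dKS(\lc_\Z)$ projects to a point of $d\Ei(\lc_\Z)$. By \cite{Cl} Theorem 3.4, this point is a map
$$t:\cofib(\Ei(\Z)\rightarrow E(\R))\rightarrow\omega.$$
Using $\eta$ and restriction of scalars, we get
$$t':\Sigma\Ei(\oo)\rightarrow\cofib(\Ei(\oo)\rightarrow E(\oo\otimes\R))\rightarrow\omega.$$

\begin{proposition}\label{pt}
The pairing $\Sigma\Ei(\Perf(\cA))\otimes E(\Coh(\cA))\rightarrow\Sigma\Ei(\oo)\overset{t'}{\rightarrow}\omega$ identifies each factor with the $d$-dual of the other.
\end{proposition}
\begin{proof}
By Lemma \ref{dev} we may assume that $\cA=\cO_X$, with $X$ regular and connected of dimension $\delta$. If $X[1/p]$ is empty then both factors vanish, so assume it is not. All cohomology below is that of $X[1/p]$. We write $R\Gamma_c$ for the fiber of restriction to $X_{\Q_p}$.

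There is a spectrum $\omega^\#$ with $dY=I^{Y\otimes\omega^\#}$. The etale sheaf $E\otimes\omega^\#$ has homotopy $\Q_p/\Z_p(a)$ in degree $2a$ and none in odd degrees, with the evident module structure over the homotopy $\Z_p(a)$ of $E$ (\cite{Cl} Corollary 2.18, Remark 2.27, Theorem 2.35). By Thomason's descent theorem and Proposition \ref{rigid}, $E(X)$ and $\Ei(X)$ have multiplicative filtrations with graded pieces $R\Gamma(\Z_p(a))[2a]$ and $R\Gamma_c(\Z_p(a))[2a]$. Tensoring with $\omega^\#$ replaces $\Z_p$ by $\Q_p/\Z_p$. The filtrations are finite on each homotopy group, because $p$ is odd or $i\in\oo$.

The pairing is multiplication followed by a map $\theta:\Ei(X)\otimes\omega^\#\rightarrow\Sigma^{-1}I$. Since $R\Gamma_c$ vanishes above degree $2\delta+1$, the step $\op{Fil}^{\delta+1}$ of the source is $1$-connective. So $\theta$ is canonically null on it, and the pairing respects the filtrations. On graded pieces it is
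$$H^k_c(\Z_p(a))\times H^{2\delta+1-k}(\Q_p/\Z_p(\delta-a))\rightarrow H_c^{2\delta+1}(\Q_p/\Z_p(\delta))\overset{\theta}{\rightarrow}\Q_p/\Z_p,$$
or the same with $\Z_p$ and $\Q_p/\Z_p$ exchanged. By Artin--Verdier duality (\cite{Mi} Chapter II) and Gabber's absolute purity \cite{Fu}, the middle group is $\Q_p/\Z_p$ and the cup product is a perfect pairing into it. It remains to see that $\theta$ is an isomorphism on this group.

Choose a closed point $x\in X[1/p]$. Then $E(x)$ is $E(X)$ with supports in $x$. By purity, $\pi_{-1}(E(x)\otimes\omega^\#)=H_x^{2\delta+1}(\Q_p/\Z_p(\delta))$, and this maps isomorphically to $H_c^{2\delta+1}(\Q_p/\Z_p(\delta))$. The nullhomotopy $\eta$ plays no role on $x$, since $x\otimes\Q$ is empty. So the restriction of $\theta$ is, up to sign, the image of $1$ under the Artin map of the finite field $k(x)$. By \cite{Cl} Theorem 0.9 this is a Frobenius element, which generates $\pi_1\dKS(k(x))\simeq\Z_p$. Hence $\theta$ is an isomorphism.
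\end{proof}

\section{Locally compact K-theory}

In this section we prove part 1 of Theorem \ref{main}. Let $\cP=\Perf(\cA)$, with $\cA$ viewed on $\mathbb{P}^n_\Z$, and write $\mathcal{E}_\cP=\op{Fun}_\Z(\cP,\mathcal{E})$ for any $\Z$-linear $\mathcal{E}$.

We use the cone construction of \cite{Cl} Section 3.1. Every localizing invariant takes $\op{cone}(\cD\rightarrow\cD')$ to the cofiber of its values on $\cD\rightarrow\cD'$, and $\lc_\Z=\op{cone}(\Perf(\Z)\rightarrow\Perf(\R))$ (\cite{Cl} Proposition 3.21 and Theorem 3.26). Since the cone is functorial, evaluation gives a functor
\begin{equation}\label{cone}
\op{cone}(\Coh(\cA)\rightarrow\Coh(\cA_\R))\rightarrow\lc_\cP.
\end{equation}

\begin{theorem}\label{lc}
The functor \eqref{cone} induces an equivalence on every localizing invariant.
\end{theorem}

The category $\lc_\Z$ is generated by three subcategories: the discrete objects $\Disc=\op{ind}(\Perf(\Z))$, the vector spaces $\op{Vec}=\Perf(\R)$, and the compact objects $\op{Comp}=\op{pro}(\Perf(\Z))$. The objects of $\Disc$ are the bounded complexes of abelian groups with countable homotopy. Let $\CG$ be generated by $\op{Vec}$ and $\op{Comp}$. It contains $\Perf(\Z)\subset\Disc$, because $\Z$ is the fiber of $\R\rightarrow\R/\Z$.

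By \cite{Cl} Lemma 3.19, $\op{Vec}$ and $\op{Comp}$ decompose $\CG$ semi-orthogonally. By the same lemma, if $y\in\Disc$ is a filtered colimit of perfect complexes $y_\alpha$, then
\begin{equation}\label{f1}
\map(x,y)=\varinjlim\map(x,y_\alpha)\qquad(x\in\CG).
\end{equation}
It follows that $\Calk:=\lc_\Z/\CG$ equals $\Disc/\Perf(\Z)$, and that
\begin{equation}\label{f2}
\map_{\Calk}(x,y)=\varinjlim\map(x,y/y_\alpha)\qquad(x\in\lc_\Z).
\end{equation}

\begin{lemma}\label{calk}
The functors $\Disc_\cP/\Coh(\cA)\rightarrow\lc_\cP/\CG_\cP\rightarrow\Calk_\cP$ are equivalences.
\end{lemma}
\begin{proof}
An object $y\in\Disc_\cP$ is a bounded complex of $\cA$-modules with countably generated quasi-coherent homotopy. Write it as a filtered colimit of uniformly bounded $y_\alpha\in\Coh(\cA)$. We claim that \eqref{f1} and \eqref{f2} hold for $x\in\CG_\cP$ and $x\in\lc_\cP$ respectively.

Indeed, an $\cA$-linear mapping spectrum $\map(x,y')$ is the totalization of the spectra $\map(\cA^{\otimes k}\otimes x,y')$, formed over $\mathbb{P}^n$. By Beilinson's resolution, $\cA^{\otimes k}$ is an extension of $n+1$ objects $\cO(-j)\otimes W$, with $W\in\Perf(\Z)$ of connectivity at least $-n$. So the formulas hold termwise. Moreover, for $y'=y_\alpha$ or $y/y_\alpha$ the terms are bounded above uniformly in $k$ and $\alpha$. Hence the totalization commutes with the colimit, proving the claim.

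Consequently maps into $y$ are computed by \eqref{f2} in each of the three categories. In particular the first functor and the composite are fully faithful.

Next we show that the composite is essentially surjective. The category $\Perf(\mathbb{P}^n)\otimes\Calk$ is the quotient of $\Perf(\mathbb{P}^n)\otimes\Disc$ by the coherent complexes. Coherent sheaves form a Serre subcategory, so the quotient inherits a bounded $t$-structure. So does $\Calk_\cP$, the category of $\cA$-modules in it, because $\cA\otimes-$ is right $t$-exact. The functor $\Disc_\cP\rightarrow\Calk_\cP$ is $t$-exact. Its essential image is thus a stable subcategory which is closed under truncation and contains the free modules $\cA\otimes z$. Every object of the heart is the cokernel of a map between objects $\pi_0(\cA\otimes z)$. So the image is everything.

Finally let $x\in\lc_\cP$, and choose an equivalence $x\simeq y$ in $\Calk_\cP$ with $y\in\Disc_\cP$. By \eqref{f2} it lifts to a map $x\rightarrow y/y_\alpha$, whose fiber lies in $\CG_\cP$. So the first functor is essentially surjective.
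\end{proof}

\begin{proof}[Proof of Theorem \ref{lc}]
Put $\cD=\Coh(\cA)$ and $\cD_\R=\Coh(\cA_\R)=\op{Vec}_\cP$. The functor \eqref{cone} gives a map of Verdier sequences
$$\xymatrix{\langle\cD_\R,\op{pro}(\cD)\rangle\ar[r]\ar[d]&\op{cone}(\cD\rightarrow\cD_\R)\ar[r]\ar[d]&\op{ind}(\cD)/\cD\ar[d]\\ \langle\op{Vec}_\cP,\op{Comp}_\cP\rangle\ar[r]&\lc_\cP\ar[r]&\Disc_\cP/\cD.}$$
The lower row is Lemma \ref{calk}, and the upper row follows from \cite{Cl} Lemma 3.19 as it did for $\Z$. Localizing invariants vanish on $\op{pro}(\cD)$, $\op{ind}(\cD)$, $\op{Comp}_\cP$ and $\Disc_\cP$, by Eilenberg swindles. So they invert the two outer vertical functors, and hence the middle one.
\end{proof}

\section{The Artin maps}

We treat two cases together: $(\cC,\cD)$ is either $(\Perf(\cA),\Coh(\cA))$ or $(\Coh(\cA),\Perf(\cA))$. Let $\cD_\R$ be the corresponding category for $\cA_\R$. The pairing $\cC\otimes\cD\rightarrow\Perf(\Z)$ gives a functor $\op{cone}(\cD\rightarrow\cD_\R)\rightarrow\lc_\cC$. Composing with $\op{Art}_\cC$, we get a map
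$$a:\cofib(\KS(\cD)\rightarrow E(\cD_\R))\rightarrow\dKS(\cC),$$
natural in the pair $(X,\cA)$. By the definition of $\op{Art}$, it is obtained by pairing with the class $\op{j}$.

\begin{theorem}\label{fiber}
If $X$ lies over $\oo$, the fiber of $a$ is naturally equivalent to $E(\cD_\R)$. If $p=2$, then for any $X$ the fiber is the $K(1)$-local $C_2$-homotopy orbits of the fiber for $\cA\otimes\Z[i]$.
\end{theorem}
\begin{proof}
By the definition of $\dKS$, the cofiber of $dE(\cC)\rightarrow\dKS(\cC)$ consists of the $\TC(\Z)$-linear maps from $\TC(\cC)$ to $\cofib(R\rightarrow\omega_{TC})=\Sigma\TC(\Z)$. On this cofiber $\KS$ acts through $\TC$. So we have a map of fiber sequences
$$\xymatrix{\cofib(\Ei(\cD)\rightarrow E(\cD_\R))\ar[r]\ar[d]^b&\cofib(\KS(\cD)\rightarrow E(\cD_\R))\ar[r]\ar[d]^a&\Sigma\TC(\cD)\ar[d]\\ dE(\cC)\ar[r]&\dKS(\cC)\ar[r]&\Sigma\map_{\TC(\Z)}(\TC(\cC),\TC(\Z)),}$$
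in which $b$ is the pairing with $t$. The right vertical map is the pairing with the image of $\op{j}$ in $\fib(R\rightarrow\omega_{TC})=\TC(\Z)$. By the construction of $\op{j}$ (\cite{Cl} Section 4), that image is $1\in R$ with its tautological nullhomotopy in $\omega_{TC}$, which is the unit of $\TC(\Z)$. So the right vertical map is an equivalence by Theorem \ref{local}. Hence $\fib(a)=\fib(b)$, and this spectrum is $K(1)$-local.

Suppose that $X$ lies over $\oo$ and $\cD=\Perf(\cA)$. Then $\eta$ splits the source of $b$ as $E(\cD_\R)\oplus\Sigma\Ei(\cD)$. On the second summand $b$ is the pairing with $t'$, which is an equivalence by Proposition \ref{pt}. So $\fib(b)\simeq E(\cD_\R)$.

Suppose instead that $X$ lies over $\oo$ and $\cC=\Perf(\cA)$. The projection $\dKS(\cC)\rightarrow d\Ei(\cC)$ has fiber $\map_{\TC(\Z)}(\TC(\cC),\omega_{TC})$. This is bounded above, hence $K(1)$-acyclic. So $\fib(a)$ is the fiber of
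$$L_{K(1)}a:\cofib(E(\cD)\rightarrow E(\cD_\R))\rightarrow d\Ei(\cC),$$
which is again the pairing with $t$. Now $\eta$ trivializes the pairing of $\Ei(\cC)$ with $E(\cD_\R)$. It thereby factors $L_{K(1)}a$ as the projection to $\Sigma E(\cD)$ followed by the pairing with $t'$. The latter is an equivalence by Proposition \ref{pt}, so $\fib(a)\simeq E(\cD_\R)$.

Finally let $p=2$ and let $X$ be arbitrary. In either case we have expressed $\fib(a)$ through $E$ of categories attached to $\cA$, $\cA_\R$ and $\cA\otimes\Z_2$, using Proposition \ref{rigid}. These only depend on $\cA[1/2]$. So they satisfy Galois descent along $\Z[1/2]\rightarrow\Z[1/2,i]$ by \cite{CMNN}. As $K(1)$-local orbits and fixed points agree, the last claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part 1 is Theorem \ref{lc}. The same theorem identifies $\op{Art}_\cP$ with $a$ for $\cC=\Perf(\cA)$. So part 2 is Theorem \ref{fiber}.
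\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
There is a Verdier sequence $\varinjlim\Coh(\cA_m)\rightarrow\Coh(\cA)\rightarrow\Coh(\cA|_U)$. The spectrum $\dKS(\cC)$ is an extension of $dE(\cC)$ and a shift of the $\TC(\Z)$-dual of $\TC(\cC)$. The first takes filtered colimits to limits. The second is $V$-complete, so it takes our colimit to a limit by Lemma \ref{cont} and \eqref{and}. Therefore
$$\dKS(\Coh(\cA|_U))=\fib\big(\dKS(\Coh(\cA))\rightarrow\varprojlim\dKS(\Coh(\cA_m))\big).$$
We define the Artin map by applying $a$, with $\cC=\Coh$, to $\cA$ and all the $\cA_m$. Theorem \ref{fiber} computes its fiber. The tower which appears is constant, since $E$ is nilinvariant.
\end{proof}

We finish by showing that the compact supports are necessary. The obstruction is the existence of line bundles without meromorphic sections on a formal neighborhood of infinity, a classical phenomenon in formal geometry. Such neighborhoods were related to Calkin categories by Efimov \cite{Ef}.

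\begin{proposition}\label{plane}
Let $k=\F_\ell$ with $\ell\neq p$, and let $U=\mathbb{A}^2_k$. Then $\op{Art}_{\Perf(U)}$ is not an equivalence.
\end{proposition}
\begin{proof}
Here $\KS=E$. Consider the functor $\lc_k\rightarrow\lc_U$ given by the origin. By Theorem \ref{main} and homotopy invariance, the composite $E(\lc_k)\rightarrow E(\lc_U)\rightarrow\dKS(U)$ is an equivalence. So it suffices to find an exact functor $\lc_U\rightarrow\mathcal{Q}$ which kills $\lc_k$ and is nonzero on $\pi_0E$.

Let $X=\mathbb{P}^2_k$, let $Z=\{s=0\}$ be the line at infinity, let $Z_m=\{s^m=0\}$, and let $\widehat{X}=\varinjlim Z_m$. We first claim that some line bundle $L$ on $\widehat{X}$ is not associated to a Cartier divisor. The maps $\op{Pic}(Z_{m+1})\rightarrow\op{Pic}(Z_m)$ are surjective, and the kernel of $\op{Pic}(Z_m)\rightarrow\op{Pic}(Z)$ has order $\ell^{(m-1)(m-2)/2}$. An effective divisor of degree $e$ on $Z$ has only $\ell^{e(m-1)}$ lifts to $Z_m$. So the classes of Cartier divisors lie in a countable union of Haar null subsets of $\op{Pic}(\widehat{X})=\varprojlim\op{Pic}(Z_m)$. This proves the claim.

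Modulo sheaves of rank zero, the abelian category of coherent sheaves on $\widehat{X}$ has finite length. In it $L$ and $\cO$ are simple, and their endomorphism rings are fields. They are not isomorphic: a roof $L\supset L'\rightarrow\cO$ would, on taking the reflexive hull of $L'$, express $L$ by a divisor. The completion of a coherent sheaf on $X$ has $\cO$ as its only composition factor.

Since $\widehat{X}$ is regular, $\Perf(\widehat{X})$ has a bounded $t$-structure with these coherent sheaves as heart. Let $\mathcal{Q}$ be its quotient by the complexes in whose homotopy $L$ does not occur as a composition factor. The heart of $\mathcal{Q}$ has finite length, with $L$ as its only simple object. By the theorem of the heart \cite{Ba} and devissage, $E(\mathcal{Q})=E(\op{End}(L))$. In particular $[L]\neq0$ in $\pi_0E(\mathcal{Q})$.

Now $\lc_U\subset\lc_X$ consists of the objects on which $s$ is invertible. By Lemma \ref{calk}, the image of such an object in $\Calk_X=\Disc_X/\Coh(X)$ is represented by some $y\in\Disc_X$ with $y|_Z$ perfect. The completion of $y$ then lies in $\Perf(\widehat{X})$. Since completion sends $\Coh(X)$ to zero in $\mathcal{Q}$, we obtain an exact functor $\lc_U\rightarrow\mathcal{Q}$. It kills $\lc_k$.

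It remains to find an object mapping to a shift of $L$. For $c\in\Perf(X)$ consider the natural map
$$R\Gamma_Z(\widehat{X},c\otimes L)\rightarrow\text{``}\varprojlim_m\text{''}R\Gamma(Z_m,c\otimes L)$$
from an object of $\op{ind}(\Perf(\Z))$ to an object of $\op{pro}(\Perf(\Z))$. With zero real component it defines an object of $\lc_\Z$ (\cite{Cl} Definition 3.13), functorially in $c$. If $c$ is supported on $Z$, the map is an equivalence of perfect complexes and the object vanishes. So we have defined an object of $\lc_U$. Its image in $\Calk_X$ is a shift of the local cohomology complex $\Gamma_ZL$, whose completion is $L$.
\end{proof}

\begin{thebibliography}{CMNN}
\small
\bibitem[AB]{AB} P. Arndt, O. Braunling, \emph{On the automorphic side of the K-theoretic Artin symbol}, arXiv:1803.00507.
\bibitem[Ba]{Ba} C. Barwick, \emph{On exact $\infty$-categories and the theorem of the heart}, Compos. Math. 151 (2015).
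\bibitem[Bh]{Bh} B. Bhatt, \emph{Prismatic F-gauges}, lecture notes (2022).
\bibitem[BCM]{BCM} B. Bhatt, D. Clausen, A. Mathew, \emph{Remarks on $K(1)$-local K-theory}, Selecta Math. 26 (2020).
\bibitem[BM]{BM} A. Blumberg, M. Mandell, \emph{K-theoretic Tate--Poitou duality and the fiber of the cyclotomic trace}, Invent. Math. 221 (2020).
\bibitem[BoM]{BoM} M. B\"okstedt, I. Madsen, \emph{Topological cyclic homology of the integers}, Ast\'erisque 226 (1994).
\bibitem[Br]{Br} O. Braunling, \emph{Local compactness as the $K(1)$-local dual of finite generation}, arXiv:2301.05943.
\bibitem[Ca]{Ca} J. Campbell, \emph{Derived Koszul duality and topological Hochschild homology}, arXiv:1401.5147.
\bibitem[Cho]{Cho} M. Cho, \emph{K-theoretic Tate--Poitou duality at prime 2}, preprint (2025).
\bibitem[Cl]{Cl} D. Clausen, \emph{A K-theoretic approach to Artin maps}, arXiv:1703.07842.
\bibitem[Cl2]{Cl2} D. Clausen, \emph{Weil--Moore anima}, arXiv:2605.11950.
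\bibitem[CM]{CM} D. Clausen, A. Mathew, \emph{Hyperdescent and \'etale K-theory}, Invent. Math. 225 (2021).
\bibitem[CMM]{CMM} D. Clausen, A. Mathew, M. Morrow, \emph{K-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. 34 (2021).
\bibitem[CMNN]{CMNN} D. Clausen, A. Mathew, N. Naumann, J. Noel, \emph{Descent in algebraic K-theory and a conjecture of Ausoni--Rognes}, J. Eur. Math. Soc. 22 (2020).
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).
\bibitem[De]{De} S. Devalapurkar, \emph{Topological Hochschild homology, truncated Brown--Peterson spectra, and a topological Sen operator}, arXiv:2303.17344.
\bibitem[Ef]{Ef} A. Efimov, \emph{Categorical formal punctured neighborhood of infinity, I}, arXiv:1711.00756.
\bibitem[ELS]{ELS} A. Elagin, V. Lunts, O. Schn\"urer, \emph{Smoothness of derived categories of algebras}, Mosc. Math. J. 20 (2020).
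\bibitem[Fu]{Fu} K. Fujiwara, \emph{A proof of the absolute purity conjecture (after Gabber)}, Adv. Stud. Pure Math. 36 (2002).
\bibitem[Gr]{Gr} J. Greenlees, \emph{Ausoni--B\"okstedt duality for topological Hochschild homology}, J. Pure Appl. Algebra 220 (2016).
\bibitem[HW]{HW} J. Hahn, D. Wilson, \emph{Redshift and multiplication for truncated Brown--Peterson spectra}, Ann. of Math. 196 (2022).
\bibitem[JSZ]{JSZ} U. Jannsen, S. Saito, Y. Zhao, \emph{Duality for relative logarithmic de Rham--Witt sheaves and wildly ramified class field theory over finite fields}, Compos. Math. 154 (2018).
\bibitem[KS]{KS} K. Kato, S. Saito, \emph{Global class field theory of arithmetic schemes}, Contemp. Math. 55 (1986).
\bibitem[KMN]{KMN} A. Krause, J. McCandless, T. Nikolaus, \emph{Polygonic spectra and TR with coefficients}, arXiv:2302.07686.
\bibitem[LT]{LT} M. Land, G. Tamme, \emph{On the K-theory of pullbacks}, Ann. of Math. 190 (2019).
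\bibitem[Ma]{Ma} A. Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, arXiv:1710.09045.
\bibitem[Mi]{Mi} J. Milne, \emph{Arithmetic duality theorems}, 2nd ed. (2006).
\bibitem[NS]{NS} T. Nikolaus, P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).
\bibitem[Ro]{Ro} J. Rognes, \emph{Topological cyclic homology of the integers at two}, J. Pure Appl. Algebra 134 (1999).
\bibitem[Sa]{Sa} K. Sato, \emph{$p$-adic \'etale Tate twists and arithmetic duality}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\bibitem[Ta]{Ta} L. Tang, \emph{Syntomic cycle classes and prismatic Poincar\'e duality}, arXiv:2210.14279.
\end{thebibliography}

\end{document}
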